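\documentclass[runningheads]{llncs}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,float,hyperref}
\newtheorem{claims}{Claim}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{A Global Analysis of Online Edge Augmentation: Survivable Network Design in Near-Logarithmic Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In online survivable network design, pairs of vertices arrive one at a time, and each pair must be joined at once by up to $k$ edge-disjoint paths. No edge can be bought twice. Gupta, Krishnaswamy and Ravi (STOC `09) gave a randomized $\widetilde O(k\log^3 n)$-competitive algorithm, while the known lower bound is $\Omega(\log n)$. The correct power of $\log n$ has been open even for $k=2$.

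We show that this power is one. For every fixed $k$, we give a randomized algorithm with competitive ratio $O(\log n\,(\log\log n)^2)$ that meets all requirements exactly. For general $k$ the ratio is $O(k^4\log n\log^2(k\log n))$.

Our analysis uses a count that resembles Bansal's crossing density. Cuts that are violated at different times cannot be uncrossed, and a single link may take part in very many crossing patterns. We count these patterns globally and show that their average number is polylogarithmic. Rounding then loses only the logarithm of this average.
\end{abstract}

\section{Introduction}

Networks are usually built before all their users are known. Each new user asks for a connection that survives a few edge failures, and edges bought earlier cannot be returned. The standard model for this situation is the following.

\begin{problem}[Online Survivable Network Design]~\\
\textit{Input:} A graph $G=(V,E)$ on $n$ vertices with costs $c_e\ge0$, and a bound $k\le n$. Requests $(u,v,r)$ with $1\le r\le k$ arrive online, and each is satisfiable in $G$.\\
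\textit{Output:} A growing set $F\subseteq E$ that contains $r$ edge-disjoint $u$--$v$ paths as soon as $(u,v,r)$ has been served.
\end{problem}

A randomized algorithm is $\alpha$-competitive if $\E[c(F)]\le\alpha\cdot\OPT$ for every request sequence fixed in advance, where $\OPT$ is the offline optimum.

The case $k=1$ is online Steiner forest, whose competitive ratio is $\Theta(\log n)$ \cite{IW,BC}. The lower bound also holds for randomized algorithms. For larger $k$, Gupta, Krishnaswamy and Ravi (GKR) \cite{GKR} obtained the ratio $\widetilde O(k\log^3n)$, where $\widetilde O$ hides powers of $\log\log n$. They embed the graph into a random spanning tree, solve a fractional set cover problem over its fundamental cycles, and round the result. Each step loses a logarithm. The optimal algorithm of Naor, Umboh and Williamson \cite{NUW} for online tree augmentation improves this to $\widetilde O(\log^2n)$ when $k=2$. To our knowledge these are the best previous bounds.

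Offline, connectivity can be raised by one at a constant loss, because the violated cuts form an uncrossable family \cite{WGMV}. Online, the graph being augmented keeps growing. Two cuts violated at different times are minimum cuts of different graphs, and uncrossing is no longer available.

Bansal \cite{Ban} met a similar obstacle in the offline augmentation of pliable families. Instead of assuming a local property that restricts crossings, he counted all crossings between active sets and a laminar witness family and divided by the number of active sets. He called this ratio the \emph{crossing density}, and showed by a token distribution that it controls the primal-dual algorithm. We use a similar ratio for online augmentation, and we borrow his terminology. The objects we count are different, and we use none of the theorems in \cite{Ban}.

\subsection{Our Contribution, Techniques and Comparison with Previous Work}

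\subsubsection{Online Survivable Network Design}~

Our main result determines the competitive ratio for every fixed $k$ up to a factor $(\log\log n)^2$.

\begin{theorem}\label{thm:main}
Online survivable network design has a randomized polynomial-time algorithm with competitive ratio $O\big(k^4\log n\,\log^2(k\log n)\big)$.
\end{theorem}

We subdivide edges to make the graph unweighted, and we raise connectivity one unit at a time. Two further results handle a single unit.

\subsubsection{Fractional Covers}~

We avoid the tree embedding. A \emph{link} of scale $d$ joins two nearby points to each other and to the current network, using $O(d)$ edges. Its initial weight depends on how fast balls grow around these points. A multiplicative update then raises the weights of the links that cross a violated cut.

As the network grows, one edge of the optimum may be represented by links of $\log n$ different scales, and one link may need $\log n$ doublings. We distribute the updates as tokens over a laminar family of intervals on a tour of the optimum. The token counts telescope, so the two logarithms do not multiply. The fractional cost is $\widetilde O(\log n)\cdot\OPT$ (Theorem~\ref{thm:frac}).

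\subsubsection{Crossing Density}~

A union bound over all cuts would force us to oversample the links by $\log n$. Instead, we assign to every violated cut a \emph{witness set} made of pieces of links that cross it. One piece can lie in many witness sets, but the total number of witness sets is only polylogarithmic per piece. This average is our crossing density.

For fixed $k$, oversampling by $O(\log\log n)$ therefore leaves cuts that can be covered offline at a polylogarithmically small fraction of the fractional cost (Theorem~\ref{thm:sample}). A crude online algorithm can afford to cover these cuts. The witness sets occur only in the analysis, so we may define them in hindsight.

\begin{table}[H]
\centering
\begin{tabular}{|c|c|c|c|}
\hline \textbf{Requirements} & \textbf{previous} & \textbf{this paper} & \textbf{lower bound}\\
\hline\hline $k=2$ & $\widetilde O(\log^2n)$ \cite{GKR,NUW} & $O(\log n(\log\log n)^2)$ & $\Omega(\log n)$\\
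\hline fixed $k\ge3$ & $\widetilde O(\log^3n)$ \cite{GKR} & $O(\log n(\log\log n)^2)$ & $\Omega(\log n)$\\
\hline general $k$ & $\widetilde O(k\log^3n)$ \cite{GKR} & $O(k^4\log n\log^2(k\log n))$ & $\Omega(\log n)$\\
\hline
\end{tabular}
\caption{Competitive ratios for online survivable network design.}
\end{table}

\begin{remark}
We do not reach $O(\log n)$ exactly. Also, our dependence on $k$ is worse than that of GKR, whose bound remains better once $k$ exceeds about $\log^{2/3}n$.
\end{remark}

\subsection{Related Work}

Jain \cite{Jain} gave a 2-approximation for the offline problem. Online, the ratio $O(\log n)$ is known when edges may be duplicated \cite{Umboh}. Hajiaghayi and Seddighin \cite{HS} study the variant that allows a small loss in connectivity. Online augmentation of a \emph{fixed} spanning graph has seen much recent progress \cite{GS,GHL,HSUZ}, including an optimal algorithm for the weighted case \cite{GHL} and an approach through geometric hitting sets \cite{HSUZ}. In our setting the graph being augmented grows and does not span $V$.

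Several of our tools are borrowed. The multiplicative update is that of Alon et al.\ \cite{AAABN}. Telescoping sums of ball growth are familiar from metric embeddings \cite{FRT,KLMN}. Our links resemble a Whitney decomposition of the complement of the network, and our rule for merging components follows the idea of Berman and Coulston \cite{BC}.

Sampling followed by repair is the method of Varadarajan \cite{Var} and Chan et al.\ \cite{CGKS}; see \cite{BGK} for online hitting sets in structured set systems. We split rectangles into anchored ones in the manner of Aronov, Ezra and Sharir \cite{AES}. We count them with the technique of Clarkson and Shor \cite{CS} and an argument that goes back to Schnyder \cite{Sch}.

\section{Preliminaries}\label{sec:prelims}

The following routine reduction is proved in Appendix~\ref{apx:unit}.

\begin{lemma}\label{lem:unit}
It suffices to prove Theorem~\ref{thm:main} for simple graphs with unit costs.
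\end{lemma}

From now on $G$ is such a graph with $N\ge4$ vertices, and $2\le k\le N$. For a subgraph or walk $A$, we write $|A|$ for its number of edges. Distances are measured in $G$, and $\Ball(v,r)$ is the set of vertices at distance at most $r$ from $v$. Logarithms are binary. We put
\[
K=\lfloor\log N\rfloor+1,\qquad \Lambda=\log(k\log N).
\]
For every integer $d\ge1$, a connected subgraph $A$ can be covered by $1+2|A|/d$ balls of radius $d$: take every $d$-th vertex of a tour around a spanning tree.

\subsection{Online Augmentation and Fractional Covers}

\begin{problem}[Online Augmentation]~\\
\textit{Input:} An integer $1\le\ell<k$. In round $t$ we receive a subgraph $H_t\supseteq H_{t-1}$ and a new pair $(u_t,v_t)$. The pair is $\ell$-edge-connected in $H_t$ and $(\ell+1)$-edge-connected in $G$.\\
\textit{Output:} A growing edge set whose union with $H_t$ makes the pair $(\ell+1)$-edge-connected by the end of round $t$.
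\end{problem}

There are at most $N^2$ rounds. We write $H$ for the last $H_t$. We assume that there is a set of $\tau\ge1$ \emph{terminals} that meets every component of every $H_t$. An edge set $F^*$ is an \textbf{offline solution} if, for every $t$, the pair $(u_t,v_t)$ is $(\ell+1)$-edge-connected in the union of $F^*$ and the component of $H_t$ containing $u_t$.

Our algorithms maintain a growing \textbf{base} $B\supseteq H_t$. Let $C$ be the component of $B$ containing $u_t$. A set $S\subseteq V(C)$ is a \textbf{violated cut} of round $t$ if $u_t\in S$, $v_t\notin S$ and $|\delta_C(S)|\le\ell$. Here $\delta_C(S)$ is the set of edges of $C$ with exactly one end in $S$. Since $C$ is connected, $\delta_C(S)$ determines $S$. Hence there are at most $N^{2k}$ violated cuts at any moment.

A walk \textbf{bridges} $S$ if it has a subwalk between $S$ and $V(C)\setminus S$ that uses no edge of $\delta_C(S)$.

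\begin{lemma}\label{lem:menger}
Let $A$ be an edge set. If every violated cut is bridged by a walk in $C\cup A$, then $(u_t,v_t)$ is $(\ell+1)$-edge-connected in $C\cup A$.
\end{lemma}
\begin{proof}
Let $S'\subseteq V$ contain $u_t$ but not $v_t$, and put $S=S'\cap V(C)$. At least $\ell$ edges of $C$ leave $S'$. If exactly $\ell$ do, then $S$ is violated, and a bridging walk supplies one more edge. \qed
\end{proof}

\begin{definition}[Fractional Cover]
A fractional cover consists of a growing base and a growing collection of \textbf{links}. A link $f$ is a walk of length at most $11N$ whose first vertex is in the base, and it has a nondecreasing weight $w_f$. Its \textbf{owner} is the component of the base containing that vertex. At the end of each round, every violated cut $S\subseteq V(C)$ must be bridged by links owned by $C$ of total weight at least $1$. The \textbf{cost} of the cover is the final value of $X=\sum_f w_f|f|$.
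\end{definition}

To \textbf{sample at rate $\beta$}, we give each link an independent Poisson process of rate $\beta$ on $[0,\infty)$. We buy the edges of $f$ once $[0,w_f]$ contains a point of its process. The expected number of edges bought is at most $\beta X$.

\section{Fractional Covers}\label{sec:frac}

In this section we prove the following theorem.

\begin{theorem}\label{thm:frac}
For every $0<\eta\le1/K$, a deterministic online algorithm maintains a fractional cover in time polynomial in $N$ and $\log(1/\eta)$. For every offline solution $F^*$, both $X$ and the number of edges that the algorithm adds to the base are
\[
O\big(|F^*|\log N\log(1/\eta)+\tau+\eta K|H|\big).
\]
\end{theorem}

\subsection{The Algorithm}

\subsubsection{Nets.}
The \emph{scales} are the $K$ powers of two between $1$ and $N$. For a scale $d$, scan the vertices in nonincreasing order of $|\Ball(v,d/16)|$. Keep $v$ if this ball is disjoint from the balls of the vertices kept so far. Let $\mathcal N_d$ be the set of kept vertices. Every vertex $v$ then has a point $\nu_d(v)\in\mathcal N_d$ with
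\begin{equation}\label{eq:net}
\dist(v,\nu_d(v))\le d/8,\qquad |\Ball(\nu_d(v),d/16)|\ge|\Ball(v,d/16)|.
\end{equation}
For $d\le8$ every vertex is kept, and we take $\nu_d(v)=v$.

A \textbf{port} is a pair $(p,d)$ with $p\in\mathcal N_d$. Put $\pi(p,d)=|\Ball(p,d/16)|/|\Ball(p,9d)|$. For every vertex $z$,
\begin{equation}\label{eq:prior}
\sum_{p\in\mathcal N_d:\ \dist(p,z)\le4d}\pi(p,d)\le1.
\end{equation}
Indeed, the small balls are disjoint subsets of $\Ball(z,5d)$, which lies inside each of the large balls.

\subsubsection{Components.}
Each component $C$ of the base has a \emph{radius} $R(C)$, which is a power of two, and a \emph{counter} in $\{0,\dots,R(C)-1\}$. A new component has radius $1$ and counter $0$. When components merge, the result takes the lexicographically largest of their (radius, counter) pairs.

The following \emph{update} is run after every change.
\begin{enumerate}
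\item While distinct components $C,C'$ satisfy $\dist(C,C')\le6\min\{R(C),R(C')\}$, add a shortest path between them to the base.
\item If a port $(p,d)$ is not yet open and some component $C$ has $R(C)\ge d$ and $\dist(p,C)\le3d$, then \emph{open} it. Fix for good a shortest path from $p$ to $C$, called its \emph{leg}. The port is owned by the component containing the end of its leg.
\item Create a link for every two distinct open ports $(p,d),(p',d')$ that have no link yet, have the same owner, and satisfy $d'\in\{d,2d\}$ and $\dist(p,p')\le2d$. The link follows the first leg backwards, then a shortest $p$--$p'$ path called the \emph{connector}, and then the second leg. Its scale is $d$, its length is at most $11d$, and its initial weight is $\eta\,\pi(p,d)\pi(p',d')$.
\end{enumerate}
After an update, distinct components are \emph{separated}: $\dist(C,C')>6\min\{R(C),R(C')\}$. It follows that $C$ owns every port $(p,d)$ with $d\le R(C)$ and $\dist(p,C)\le3d$.

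The \emph{anchor} of a port owned by $C$ is the first vertex of $C$ on its leg. It can move as $C$ grows. A link owned by $C$ \textbf{crosses} $S\subseteq V(C)$ if its connector has no edge of $C$ and exactly one of its two anchors is in $S$. Such a link bridges $S$, because its subwalk between the anchors has no edge of $C$.

\subsubsection{A round.}
Add $H_t$ to the base and update. While some violated cut $S\subseteq V(C)$ is crossed by total weight less than $1$, perform a \textbf{step}:
\begin{enumerate}
\item Multiply the weight of each link crossing $S$ by $1+1/d$, where $d$ is its scale.
\item Increase the counter of $C$. If it reaches $R(C)$, double $R(C)$ and reset the counter to $0$.
\item Update.
\end{enumerate}
One minimum cut computation finds such an $S$. Give the edges of $C$ a large capacity, and treat each link whose connector has no edge of $C$ as a weighted edge between its anchors. When the loop ends, the condition for a fractional cover holds.

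\subsection{Proof of Theorem \ref{thm:frac}}

Let $Y$ be the number of steps. We first bound the costs in terms of $Y$.

\begin{claims}\label{clm:cost}
The algorithm adds at most $6(Y+\tau)$ edges to the base, and $X=O(Y+\tau+\eta K|H|)$.
\end{claims}
\begin{proof}
Consider the sum of all radii and counters. It rises by one with each step and each new component, and there are at most $\tau$ new components. Adding a path of length $j$ lowers the sum by at least $j/6$. This proves the first statement, and it shows that $\sum_CR(C)\le Y+\tau$ at the end.

A step raises $\sum_fw_f|f|$ by at most $11$, so it remains to bound the initial weights. Fix a final component $C$ and a scale $d\le R(C)$. Cover $C$ by $1+2|C|/d$ balls of radius $d$. By \eqref{eq:prior}, the values $\pi(p,d)$ of its ports sum to at most $1+2|C|/d$. Again by \eqref{eq:prior}, the values $\pi(p',d')$ of the partners of one port, with $d'\in\{d,2d\}$, sum to at most $2$. So the initial weights contribute at most
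\[
22\eta\sum_C\ \sum_{d\le R(C)}(d+2|C|)\le44\eta\,(Y+\tau+K|B|).
\]
Finally, $|B|\le|H|+6(Y+\tau)$ and $\eta K\le1$. \qed
\end{proof}

Consider a step with cut $S\subseteq V(C)$. The graph $(C\cup F^*)\setminus\delta_C(S)$ contains a $u_t$--$v_t$ path. Hence $F^*$ contains a \emph{hop}: a walk between $S$ and $V(C)\setminus S$ with no edge and no inner vertex in $C$. Assign the step to a component $W$ of $F^*$ that contains a hop. Call the step \textbf{near} if every vertex of $W$ is within distance $R(C)$ of $C$, and \textbf{far} otherwise.

\begin{claims}\label{clm:far}
At most $3K|W|$ far steps are assigned to $W$.
\end{claims}
\begin{proof}
In such a step, $R=R(C)$ is a scale and $R<|W|$. Fix $R$, and cover $W$ by at most $3|W|/R$ balls of radius $R$. Since $C$ meets $W$, we can charge the step to a center $z$ with $\dist(z,C)\le R$.

Suppose a later step, with component $C'$ of radius $R$, is also charged to $z$. At that time, the component containing $C$ has radius at least $R$ and lies within distance $2R$ of $C'$. By separation it equals $C'$. So the counters of the steps charged to $z$ strictly increase, and there are at most $R$ such steps. Summing over $z$ and $R$ proves the claim. \qed
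\end{proof}

The hops of different near steps may be unrelated paths of $W$. The next claim places them all on one walk.

\begin{claims}\label{clm:tour}
There is a closed walk $Z$ in $W$ of length $2|W|$ such that every near step assigned to $W$ has a hop that is a subwalk of $Z$.
\end{claims}
\begin{proof}
Take two such steps, with components $C$ and later $C'$. Let $\hat C$ be the component containing $C$ at the later step. Both $\hat C$ and $C'$ meet $W$, and each has all of $W$ within its radius. So $\dist(\hat C,C')\le\min\{R(\hat C),R(C')\}$, and $\hat C=C'$ by separation. The components of these steps therefore form an increasing chain. Order $V(W)$ so that each of them meets $V(W)$ in a prefix.

Build a tree $T$ by inserting the vertices of $W$ in reverse order. When $v$ is inserted, consider the subgraph of $W$ induced by the vertices inserted before it. Add one edge from $v$ to each component of this subgraph that is adjacent to $v$. For every other edge $vv'$ into this subgraph, attach to $v'$ a new leaf, regarded as a copy of $v$. The tree $T$ has $|W|$ edges. Let $Z$ be the image in $W$ of a tour around $T$, started at the first vertex of the order.

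Fix a near step and its prefix $U=V(C)\cap V(W)$. A hop with one edge is a subwalk of $Z$. Otherwise, the inner vertices of the hop lie in one component of $W-U$. By construction this component is spanned by a subtree of $T$, and each of its edges to $U$ is incident with that subtree.

Extend the subtree to a maximal subtree $T'$ containing no vertex of $U$ and no copy of one. The edges leaving $T'$ end at vertices of $U$ or their copies, on both sides of $S$. In the cyclic order of the tour, two consecutive such edges end on different sides. The tour enters $T'$ by one of them and next leaves $T'$ by the other. This part of the tour is a hop. It is a subwalk of $Z$ because the tour starts outside $T'$. \qed
\end{proof}

Repeat part of $Z$ to obtain a walk $z_0,\dots,z_M$, where $M$ is a power of two and $2|W|\le M<4|W|$. For each scale $d\le|W|$, split the nonnegative integers into consecutive \emph{$d$-blocks} of length $b_d=\lceil d/64\rceil$. These blocks form a laminar family. Let $[i]_d$ be the first position of the $d$-block containing $i$, and define the port
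\[
P_d(i)=\big(\nu_d(z_{[i]_d}),\,d\big).
\]
Its point is within distance $9d/64$ of $z_i$, and it equals $z_i$ when $d\le8$.

\begin{claims}\label{clm:witness}
In every near step assigned to $W$, the cut is crossed by a link between $P_d(i)$ and $P_{d'}(i+1)$, for some $i<M$ and scales $d,d'\le|W|$.
\end{claims}
\begin{proof}
Take a hop on $Z$. For each of its positions $i$, let $d_i$ be the largest scale that is at most $\max\{1,\dist(z_i,C)\}$. Then $d_i\le\min\{R(C),|W|\}$, and consecutive scales differ by a factor of at most two. The point of $P_{d_i}(i)$ is within distance $3d_i$ of $C$, so $C$ owns this port.

At each end of the hop, the anchor of the port is the end itself. Hence the anchors at some consecutive positions $i$ and $i+1$ lie on different sides of $S$. Let $d=\min\{d_i,d_{i+1}\}$. The two points are at distance at most $27d/64+1\le2d$, so the link exists.

It remains to check its connector. If both scales are at most $8$, the connector is the edge $z_iz_{i+1}$, which is not in $C$. Otherwise $d\ge8$, and the connector has length at most $35d/64$. The point of scale $d$ is at distance at least $55d/64$ from $C$, so the connector misses $C$. \qed
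\end{proof}

\noindent\fbox{\parbox{0.98\textwidth}{\textit{Token Distribution}\\ For each near step assigned to $W$, take a link and a position $i$ as in Claim~\ref{clm:witness}. Let $d$ be the scale of the link. Spread one token evenly over the $d$-block containing $i$.}}

\begin{claims}\label{clm:tokens}
Each position $j<M$ receives $O(\log N\log(1/\eta))$ tokens.
\end{claims}
\begin{proof}
Fix a scale $d$ and the $d$-block containing $j$. At most six links send tokens to this block at scale $d$. Indeed, there are three choices for the ordered pair of scales, and $i$ either is or is not the last position of the block.

Each port of these links has the form $(\nu_{d'}(z),d')$, where $d'\in\{d,2d\}$ and $\dist(z,z_j)\le2b_d$. We have $|\Ball(z,d'/16)|\ge|\Ball(z_j,d/64)|$. For $d\ge64$ this holds by inclusion, and for $d<64$ the right side is $1$. Also $\Ball(\nu_{d'}(z),9d')\subseteq\Ball(z_j,32d)$. By \eqref{eq:net}, each port satisfies
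\[
\log(1/\pi)\le g_j(d):=\log\frac{|\Ball(z_j,32d)|}{|\Ball(z_j,d/64)|}.
\]

A weight is raised only while it is below $1$, and $1+1/d\ge2^{1/d}$. So a link of scale $d$ with initial weight $w\le1/2$ is raised at most $2d\log(1/w)$ times. The block therefore receives at most $12d\,(\log(1/\eta)+2g_j(d))$ tokens at scale $d$. Position $j$ gets a share of at most $64/d$.

The two radii in $g_j(d)$ differ by the factor $2^{11}$. Hence the sum over all scales telescopes, and $\sum_dg_j(d)\le11\log N$. Position $j$ receives $O(K\log(1/\eta)+\log N)$ tokens in total. \qed
\end{proof}

Claims \ref{clm:far} and \ref{clm:tokens} give $Y=O(|F^*|\log N\log(1/\eta))$. The argument applies to every finite part of the execution, so taking $F^*=E$ also bounds the running time. Claim~\ref{clm:cost} now proves Theorem~\ref{thm:frac}. \qed

\section{Crossing Density}\label{sec:density}

In this section we show that sampling at a low rate leaves very little to be covered.

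\begin{theorem}\label{thm:sample}
There is a rate $\beta=O(k^3\Lambda)$ with the following property. Take a fractional cover of cost $X$ that does not depend on the sampling, and sample it at rate $\beta$. Let $H'_t$ be the base together with the links bought by the end of round $t$. Then the instance with graphs $H'_t$ and the same pairs has an offline solution $F'$ with
\[
\E|F'|\le\frac{X}{k\log^3N}+\frac1N.
\]
\end{theorem}

\subsection{Particles and their Red-Green Coloring}

Let $a$ be a large absolute constant, and set
\[
\theta=\lceil2a\log N\rceil,\qquad q=a\Lambda/\theta\le1,\qquad m=8k\theta,\qquad \mu=72k^2m,\qquad \beta=2q\mu=1152\,ak^3\Lambda.
\]
Give each link a Poisson process of rate $\mu$. Each point of this process in $[0,w_f]$ is a \textbf{particle}, which we regard as a copy of the walk $f$. Color each particle \textbf{red} with probability $q$ and, independently, \textbf{green} with probability $q$. The colored points form a Poisson process of rate at most $\beta$. We may therefore couple them with the sampling, so that a link is bought as soon as it has a colored particle.

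Consider a violated cut at the end of a round. The number of particles on links that bridge it and are owned by its component is Poisson with mean at least $\mu$. This number is below $\mu/2$ with probability at most $e^{-\mu/8}$. If that happens for any of the at most $N^{2k+2}$ violated cuts, we take $F'=E$. This contributes at most $1/N$ to $\E|F'|$. From now on we fix a set of particles for which it does not happen. Only the colors remain random.

Group the components at the ends of the rounds into \emph{chains}. A component that contains components from the previous round continues the chain of one with the most vertices. Any other component starts a new chain. When the owner of a link changes chain, its number of vertices at least doubles. Thus each link takes part in at most $K$ chains.

We treat each chain separately, and take the union of the sets $F'$ at the end. Fix a chain, and write $C_t$ for its component after round $t$. A particle is \emph{born} in the first round $t$ in which it exists and its link is owned by $C_t$. Order the particles of the chain by birth, breaking ties independently of the colors. Let $L$ be their total length.

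We grow a connected graph $D$. In round $t$ we first add $C_t$ to $D$, and then process the particles born in that round in order.

\medskip
\noindent\fbox{\parbox{0.98\textwidth}{\textit{Repair Phase I}\\ A \emph{gap} of the current particle is a maximal subwalk with no edge in the current $D$. It is \emph{crowded} if at least $2\theta$ earlier particles share an edge with it, and \emph{thin} otherwise. Add the crowded gaps to $D$ and to $F'$. Then, if the particle is red, add all its edges to $D$.}}
\medskip

Every gap starts at a vertex of $D$, so $D$ stays connected. Let $D_t$ be its value after round $t$. Then $D_t$ lies in the union of $F'$ and the component of $H'_t$ containing $C_t$.

\begin{claims}\label{clm:phase1}
Phase I adds at most $2e^{-q\theta}L$ edges to $F'$ in expectation. Every edge lies in thin gaps of at most $2\theta$ particles.
\end{claims}
\begin{proof}
Fix one occurrence $e$ of an edge on a particle. Consider the shortest subwalk ending with $e$ that shares edges with at least $\theta$ earlier particles, and the shortest such subwalk starting with $e$. These subwalks, when they exist, do not depend on the colors.

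If $e$ lies in a crowded gap, then one of the two subwalks exists and lies inside that gap. It then shares no edge with an earlier red particle. For each of the two, this has probability at most $(1-q)^\theta$. Summing over $e$ gives the first statement. For the second, consider the last particle that has the given edge in a thin gap. \qed
\end{proof}

The graph $D$ may later touch a thin gap in many places. A position of the gap \emph{appears} once the gap exists and the vertex at that position is in $D$. Order the positions by appearance, beginning with the start of the gap. When any further position appears, it creates a \textbf{segment}: the subwalk joining it to the nearest position on the gap that appeared before it.

At all times, the existing segments of a gap form a spanning tree on the positions that have appeared. Positions that create segments of length at least $d$ are at least $d$ apart. Summing over the powers of two $d$, we obtain
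\begin{equation}\label{eq:segments}
\sum_{\text{segments }\sigma}|\sigma|=O(L\log N).
\end{equation}

\subsection{Witness Sets}

Choose a spanning tree $T$ of the final $D$ that restricts to a spanning tree of every $D_t$. Number its vertices in depth-first order. Each segment has three coordinates: the numbers of its two ends, and its rank in the order of creation.

A \emph{frame} consists of two dyadic intervals $I,J$ of vertex numbers, together with a direction for each. For a frame and a power of two $d\ge1$, let $\mathcal X_d$ be the set of segments of length at least $d$ whose first two coordinates lie in $I\times J$. Order the first two coordinates in the chosen directions, and break ties by a fixed rule.

An \emph{orthant set} consists of all members of $\mathcal X_d$ that lie below given thresholds in all three coordinates. It is \emph{tight} if no smaller orthant set has segments from the same set of particles.

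\begin{definition}[Witness Set]
Take a tight orthant set in $\mathcal X_d$ whose segments come from at least $m/2$ and at most $m$ particles. For each of these particles, choose one of its longest segments in the set. The chosen segments form a witness set $\Gamma$ of scale $d(\Gamma)=d$.
\end{definition}

The witness sets do not depend on the green coloring. A single segment may belong to very many of them, so we count them globally.

\begin{definition}[Crossing Density]
The crossing density of the chain is
\[
\rho=\sum_{\text{witness sets }\Gamma}d(\Gamma)\ \Big/\sum_{\text{segments }\sigma}|\sigma|,
\]
with $\rho=0$ if there are no segments.
\end{definition}

\begin{lemma}\label{lem:density}
$\rho=O(m^2\log^2N)$.
\end{lemma}
\begin{proof}
Consider any $h$ points with three coordinates and no ties. Call a nonempty orthant set \emph{basic} if each of its points is its largest point in some coordinate. A basic set has at most three points. We show that there are at most $19h$ basic sets.

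In a basic pair, one point $\sigma$ exceeds the other in two coordinates. The other point has the smallest third coordinate among all points below $\sigma$ in those two coordinates. So $\sigma$ has at most three such partners, and the graph of basic pairs can be oriented with out-degree at most three. It therefore has at most $3h$ edges and is $6$-degenerate, which gives at most $15h$ triangles. Every basic triple is a triangle of this graph. Adding the singletons gives $19h$.

Now fix a frame and $d$, and take a tight orthant set $O$ with at most $m$ particles. Removing its largest segment in any coordinate leaves an orthant set. By tightness, that segment is the only one from its particle in $O$. These at most three extreme segments determine $O$.

Keep each particle, with all its segments, independently with probability $1/m$. With probability at least $m^{-3}(1-1/m)^m\ge m^{-3}/4$, exactly the extreme segments of $O$ survive in $O$. They then form a basic set of the surviving points. The expected number of survivors is $|\mathcal X_d|/m$, so there are at most $76m^2|\mathcal X_d|$ sets $O$.

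Finally, a segment $\sigma$ belongs to $O(\log^2N)$ frames, and the powers of two $d\le|\sigma|$ sum to less than $2|\sigma|$. \qed
\end{proof}

\noindent\fbox{\parbox{0.98\textwidth}{\textit{Repair Phase II}\\ A witness set $\Gamma$ \emph{fails} if it does not contain $k+1$ pairwise edge-disjoint segments of green particles. If $\Gamma$ fails, add to $F'$ all its segments of length less than $2d(\Gamma)$.}}

\begin{claims}\label{clm:phase2}
Phase II adds $O(m\rho\,e^{-q\theta/4}L\log N)$ edges to $F'$ in expectation over the green coloring.
\end{claims}
\begin{proof}
Scan $\Gamma$ from the latest particle to the earliest. Skip a segment if it shares an edge with a selected one. Otherwise reveal whether its particle is green, and select it if so.

Segments lie in thin gaps, so each selection causes fewer than $2\theta$ skips. If $\Gamma$ fails, then at most $k$ segments are selected, and at least $m/2-2k\theta=2k\theta$ colors are revealed. At most $k$ of the first $2k\theta$ revealed particles are then green. Since $q\theta\ge1$, the Chernoff bound shows that this has probability at most $e^{-q\theta/4}$.

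A failure costs at most $2m\,d(\Gamma)$ edges. The claim follows from the definition of $\rho$ and \eqref{eq:segments}. \qed
\end{proof}

\subsection{Proof of Theorem \ref{thm:sample}}

\begin{claims}\label{clm:feasible}
Let $S\subseteq V(C_t)$ be a violated cut at the end of round $t$. Then $S$ is bridged by a walk in the union of $D_t$, $F'$ and the green particles born by round $t$.
\end{claims}
\begin{proof}
Put $Q=\delta_{C_t}(S)$. We may assume that no walk in $D_t$ bridges $S$. Every component of $D_t\setminus Q$ meets $C_t$, so it meets exactly one of $S$ and $V(C_t)\setminus S$. This gives every vertex of $D_t$ a \emph{side}. Call a segment \emph{separated} if it exists after round $t$ and its ends lie on different sides. It suffices to find a separated segment that avoids $Q$ and is either green or contained in $F'$.

\emph{Many particles have a separated segment.} At least $\mu/2$ particles born by round $t$ bridge $S$. On the bridging subwalk of such a particle, take two consecutive visits to $V(D_t)$ that lie on different sides. The part between them has no edge of $D_t$, so it lies in a thin gap. The segments of this gap connect the two positions, and so one of these segments is separated.

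\emph{Many of them occur in one orthant set.} Each edge of $Q\cap T$ cuts off an interval of vertex numbers. So the numbers split into at most $2k+1$ intervals, each contained in one component of $T\setminus Q$. Since $T$ restricts to a spanning tree of $D_t$, the vertices of $D_t$ in one interval all have the same side. The separated segments are therefore exactly the existing segments in a union of at most $9k^2$ products of two intervals.

Every interval is the union of a suffix of a dyadic interval and a prefix of a dyadic interval. Hence the separated segments form a union of at most $36k^2$ orthant sets, each in the set $\mathcal X_1$ of some frame. One of them has segments from at least $\mu/(72k^2)=m$ particles. Lower its third threshold until it has exactly $m$ particles.

\emph{A witness set.} Call a particle \emph{spoiled} if one of its thin gaps contains an edge of $Q$. By Claim~\ref{clm:phase1}, at most $2k\theta=m/4$ particles are spoiled.

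Start from the orthant set just found and $d=1$. Shrink the current set to a tight orthant set in $\mathcal X_d$ with the same particles, and let $\Gamma$ be its witness set. Stop if $\Gamma$ has a segment of length less than $2d$ that avoids $Q$. Otherwise, intersect the current set with $\mathcal X_{2d}$, double $d$, and repeat.

A particle is lost in this process only if its segment in $\Gamma$ has length less than $2d$. That segment meets $Q$, so the particle is spoiled. Thus at least $3m/4$ particles always remain, and $\Gamma$ is always defined. Since $\mathcal X_d$ is empty for large $d$, the process stops.

All segments of the final $\Gamma$ are separated. If $\Gamma$ fails, Phase II puts one that avoids $Q$ into $F'$. Otherwise $\Gamma$ has $k+1$ edge-disjoint green segments, and one of them avoids $Q$. \qed
\end{proof}

By Claim~\ref{clm:feasible} and Lemma~\ref{lem:menger}, the union $F'$ over all chains is an offline solution for the graphs $H'_t$.

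It remains to bound its size. The values $L$ of all chains have expected sum at most $K\mu X$. Claims \ref{clm:phase1} and \ref{clm:phase2} and Lemma~\ref{lem:density} give
\[
\E|F'|\le O\big(m^3\mu\log^4N\big)\,e^{-a\Lambda/4}X+\frac1N
\le O\big(a^4k^6\log^8N\big)\,(k\log N)^{-a/4}X+\frac1N .
\]
Since $k\log N\ge4$, a large enough absolute constant $a$ makes the first term at most $X/(k\log^3N)$. This proves Theorem~\ref{thm:sample}. \qed

\section{Online Survivable Network Design}\label{sec:main}

We now combine the two theorems. We begin with the crude algorithm that covers the cuts missed by the sample.

\begin{lemma}\label{lem:crude}
Online augmentation has a randomized algorithm of expected cost $O\big(k\log^3N\,|F^*|+k\tau\log N\big)$, for every offline solution $F^*$.
\end{lemma}
\begin{proof}
Run the algorithm of Theorem~\ref{thm:frac} with $\eta=N^{-3}$, and buy the edges that it adds to the base. Their number and $X$ are both $O(|F^*|\log^2N+\tau)$. Sample at rate $(2k+5)\ln N$.

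A given violated cut is bridged by no bought link with probability at most $N^{-2k-5}$. By Lemma~\ref{lem:menger} and a union bound, all pairs are served with probability at least $1-N^{-3}$. If a pair is not served, buy the whole component of $G$ containing it. This adds at most $1$ to the expected cost. \qed
\end{proof}

\begin{lemma}\label{lem:layer}
Online augmentation has a randomized algorithm of expected cost at most
\[
O\big(k^3\Lambda^2\log N\big)\cdot(|F^*|+\tau)+|H|/k,
\]
for every offline solution $F^*$.
\end{lemma}
\begin{proof}
Let $\beta$ be the rate from Theorem~\ref{thm:sample}. Put $\eta=1/(c_0k\beta K)$ for a large absolute constant $c_0$, so that $\log(1/\eta)=O(\Lambda)$. Each round has two stages.

The first stage runs the algorithm of Theorem~\ref{thm:frac} with this $\eta$, buys the edges added to the base, and samples at rate $\beta$. Sampled links are not added to its base, so the fractional cover does not depend on the sampling. The second stage passes $H'_t$ and $(u_t,v_t)$ to an independent copy of the algorithm of Lemma~\ref{lem:crude}. This serves the pair. Every component of $H'_t$ still contains a terminal.

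The first stage ignores the second. We may therefore condition on the first stage and apply Lemma~\ref{lem:crude} with the offline solution $F'$ of Theorem~\ref{thm:sample}. The second stage has expected cost
\[
O\big(k\log^3N\cdot\E|F'|+k\tau\log N\big)=O(X+k\tau\log N).
\]
The sampling costs at most $\beta X$ in expectation. By Theorem~\ref{thm:frac}, the expected total is
\[
O\big(\beta\,(\Lambda\log N\,|F^*|+\tau+\eta K|H|)+k\tau\log N\big).
\]
For large $c_0$, the term containing $|H|$ is at most $|H|/k$. \qed
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma~\ref{lem:unit} we may assume unit costs. The terminals are the endpoints of the requests. Each is incident with an edge of the optimum, so $\tau\le2\,\OPT$.

We maintain graphs $H^1\subseteq\dots\subseteq H^k$ such that every request $(u,v,r)$ is $\min\{r,\ell\}$-edge-connected in $H^\ell$. The graph $H^1$ is built by the algorithm of Berman and Coulston \cite{BC}. It is a deterministic polynomial-time $O(\log N)$-competitive algorithm for online Steiner forest, so it also handles the case $k=1$. We postpone any of its edges until they are connected to a terminal.

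For $\ell<k$, the graph $H^{\ell+1}$ consists of $H^\ell$ and the edges bought by an independent copy of the algorithm of Lemma~\ref{lem:layer}. This copy receives the current $H^\ell$ whenever a pair is first requested with $r>\ell$. All purchases are attached to components that contain terminals.

No layer uses the purchases of a later one. So we may condition on the earlier layers and apply Lemma~\ref{lem:layer}, with the offline optimum as $F^*$. This gives
\[
\E|H^{\ell+1}|\le(1+1/k)\,\E|H^\ell|+O\big(k^3\Lambda^2\log N\big)\cdot\OPT.
\]
Since $(1+1/k)^k<3$, we conclude that $\E|H^k|=O(k^4\Lambda^2\log N)\cdot\OPT$. The graph $H^k$ meets every requirement, and each layer runs in polynomial time. \qed

\begin{thebibliography}{99}
\bibitem{AAABN} Alon, N., Awerbuch, B., Azar, Y., Buchbinder, N., Naor, J.: A general approach to online network optimization problems. ACM Trans. Algorithms (2006)
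\bibitem{AES} Aronov, B., Ezra, E., Sharir, M.: Small-size $\varepsilon$-nets for axis-parallel rectangles and boxes. SIAM J. Comput. (2010)
\bibitem{Ban} Bansal, I.: A global analysis of the primal-dual method for edge augmentation problems. arXiv:2308.15714
\bibitem{BC} Berman, P., Coulston, C.: On-line algorithms for Steiner tree problems. In: STOC (1997)
\bibitem{BGK} Bhore, S., Gupta, A., Kumar, A.: Improved online hitting set algorithms for structured and geometric set systems. Preprint
\bibitem{CGKS} Chan, T.M., Grant, E., K\"onemann, J., Sharpe, M.: Weighted capacitated, priority, and geometric set cover via improved quasi-uniform sampling. In: SODA (2012)
\bibitem{CS} Clarkson, K.L., Shor, P.W.: Applications of random sampling in computational geometry, II. Discrete Comput. Geom. (1989)
\bibitem{FRT} Fakcharoenphol, J., Rao, S., Talwar, K.: A tight bound on approximating arbitrary metrics by tree metrics. J. Comput. Syst. Sci. (2004)
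\bibitem{GHL} Garg, M., Hommelsheim, F., Lindermayr, A.: Optimal online weighted connectivity augmentation. arXiv:2610.42046
\bibitem{GS} Garg, M., Subramanian, A.: Online connectivity augmentation. arXiv:2606.18160
\bibitem{GKR} Gupta, A., Krishnaswamy, R., Ravi, R.: Online and stochastic survivable network design. SIAM J. Comput. (2012). Preliminary version in STOC 2009
\bibitem{HS} Hajiaghayi, M., Seddighin, S.: Online survivable network design with arbitrarily small connectivity loss. arXiv:2611.16521
\bibitem{HSUZ} Hathcock, D., Subramanian, A., Umboh, S.W., Zlatin, M.: Weighted and unweighted online connectivity augmentation via geometric hitting set. arXiv:2611.08570
\bibitem{IW} Imase, M., Waxman, B.M.: Dynamic Steiner tree problem. SIAM J. Discrete Math. (1991)
\bibitem{Jain} Jain, K.: A factor 2 approximation algorithm for the generalized Steiner network problem. Combinatorica (2001)
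\bibitem{KLMN} Krauthgamer, R., Lee, J.R., Mendel, M., Naor, A.: Measured descent: a new embedding method for finite metrics. Geom. Funct. Anal. (2005)
\bibitem{NUW} Naor, J., Umboh, S.W., Williamson, D.P.: Tight bounds for online weighted tree augmentation. Algorithmica (2022)
\bibitem{Sch} Schnyder, W.: Planar graphs and poset dimension. Order (1989)
\bibitem{Umboh} Umboh, S.W.: Online network design algorithms via hierarchical decompositions. In: SODA (2015)
\bibitem{Var} Varadarajan, K.: Weighted geometric set cover via quasi-uniform sampling. In: STOC (2010)
\bibitem{WGMV} Williamson, D.P., Goemans, M.X., Mihail, M., Vazirani, V.V.: A primal-dual approximation algorithm for generalized Steiner network problems. Combinatorica (1995)
\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lem:unit}}\label{apx:unit}

Keep only the $k$ cheapest edges between each pair of vertices. This does not change the optimum, and it gives $|E|\le n^3$. Buy all edges of cost zero.

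After each request, run Jain's deterministic 2-approximation \cite{Jain} on the requests so far. Maintain a guess $\gamma$, initially $0$. Whenever the computed cost exceeds $\gamma$, set $\gamma$ to twice that cost and start a new phase. During a phase the optimum is at most $\gamma$. The guesses at least double, and the last one is at most $4\,\OPT$, so they sum to at most $8\,\OPT$.

At the start of a phase, discard the edges of cost greater than $\gamma$. Replace every other edge $e$ by a path of $\lfloor|E|c_e/\gamma\rfloor+2$ unit edges. The new graph is simple and has $N=n^{O(1)}$ vertices. Its optimum is at most $3|E|$ throughout the phase.

Run a fresh copy of the unit-cost algorithm on this graph, giving it all earlier requests first. Buy an original edge once its whole path has been bought. A path between original vertices uses only whole subdivided edges, so all requirements are met.

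Each original edge costs at most $\gamma/|E|$ per unit edge on its path. If the unit-cost algorithm is $\alpha$-competitive, the phase therefore costs at most $3\alpha\gamma$ in expectation. The total is at most $24\alpha\,\OPT$. Since $\log N=O(\log n)$, the ratio in Theorem~\ref{thm:main} is preserved. \qed

\end{document}
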